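\documentclass[a4paper]{amsart}

\usepackage{amsthm,amssymb,mathtools,enumerate}
\usepackage[margin=2.5cm]{geometry}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}

\newcommand\bR{\mathbb{R}}
\newcommand\bZ{\mathbb{Z}}
\newcommand\fa{\mathfrak{a}}
\newcommand\CC{\mathcal{C}}
\newcommand\EE{\mathcal{E}}
\newcommand\OO{\mathcal{O}}
\newcommand\TT{\mathcal{T}}
\newcommand\sse{\subseteq}
\DeclareMathOperator\Ind{Ind}
\DeclareMathOperator\im{im}
\DeclareMathOperator\dv{div}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{que}[thm]{Question}

\begin{document}

\title{Common zeros of commuting $C^2$ vector fields on $3$--manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Commuting vector fields, Poincar\'e--Hopf index, fixed point, Kopell's Lemma}

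\begin{abstract}
Let $X$ be a $C^2$ vector field on a $3$--manifold, and let $U$ be a relatively compact open set in which $X$ has nonzero Poincar\'e--Hopf index. We prove that every commuting family of $C^2$ vector fields containing $X$ has a common zero in $U$. This answers a question of Bonatti from 1992 for vector fields of class $C^2$, and so proves the Bonatti--Santiago conjecture in that regularity. The statement was known for analytic vector fields, and under additional geometric or dynamical hypotheses, but was open in general even for two $C^\infty$ vector fields. The main tool is a planar version of Kopell's Lemma, which we obtain from a maximum principle for displacements. We also show that the statement fails for continuous vector fields with commuting flows. The $C^1$ case remains open.

\smallskip
{\noindent\footnotesize \textbf{MSC\textup{2020}:} Primary 37C85. Secondary 37C25, 57R25.}
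\end{abstract}

\maketitle

\section{Introduction}

In this paper, we study the extent to which the Poincar\'e--Hopf index detects fixed points of actions of $\bR^k$ in dimension three. Lima~\cite{Lima} proved that commuting vector fields on a closed surface of nonzero Euler characteristic have a common zero. Since closed $3$--manifolds have Euler characteristic zero, the three--dimensional counterpart of this theorem has to be a local statement.

Throughout, $M$ is a smooth $3$--manifold without boundary, not necessarily compact or orientable. Two vector fields \emph{commute} if their Lie bracket vanishes; we do not assume that they are complete. If $U\sse M$ is a relatively compact open set and $X$ has no zero on $\partial U$, then $\Ind(X,U)$ denotes the sum of the indices of the zeros in $U$ of a generic small perturbation of $X$.

The following was posed as a problem by Bonatti~\cite[Probl\`eme 2]{Bonatti92}, and was formulated as a conjecture by Bonatti--Santiago~\cite{BS}; see also~\cite{ABS}.

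\begin{conj}\label{conj:main}
Let $X$ and $Y$ be commuting $C^1$ vector fields on $M$, and let $U$ be a relatively compact open set such that $X$ has no zero on $\partial U$. If $\Ind(X,U)\ne0$, then $X$ and $Y$ have a common zero in $U$.
\end{conj}

\subsection{Main result}
We prove the conjecture for vector fields of class $C^2$, and for any number of them.

\begin{thm}\label{thm:main}
Let $\fa$ be a family of pairwise commuting $C^2$ vector fields on a $3$--manifold $M$, and let $X\in\fa$. Let $U\sse M$ be a relatively compact open set such that $X$ has no zero on $\partial U$ and $\Ind(X,U)\neq0$. Then there is a point of $U$ at which every member of $\fa$ vanishes.
\end{thm}

There is no hypothesis on the dynamics of the vector fields, or on the set where they are collinear. We do not prove Conjecture~\ref{conj:main} in its original $C^1$ regularity.

A vector field pointing inward along the boundary of a compact $3$--dimensional domain $B$ has index $-\chi(B)$ there. We therefore have the following consequence, which applies for instance to every flow on $\bR^3$ with a trapping ball.

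\begin{cor}
Let $B\sse M$ be a compact domain with smooth boundary such that $\chi(B)\ne0$. If a commuting family of $C^2$ vector fields has one member that points inward along $\partial B$, then the family has a common zero in $B$.
\end{cor}

Let us compare Theorem~\ref{thm:main} with earlier work. Bonatti~\cite{Bonatti92} proved Conjecture~\ref{conj:main} for analytic vector fields, and Hirsch~\cite{Hirsch} extended this to abelian Lie algebras of analytic vector fields. Bonatti--Santiago~\cite{BS} proved the $C^1$ statement when the collinearity locus of $X$ and $Y$ is contained in a closed $C^1$ surface, and they singled out the $C^2$ case as a natural goal. To our knowledge, the strongest result without such a geometric assumption was the following.

\begin{thm}[Alvarez--Bonatti--Santiago~\cite{ABS}]\label{thm:abs}
Let $X$ and $Y$ be commuting $C^3$ vector fields on $M$, such that $X$ has no zero on $\partial U$ and $Y$ has no zero in $U$. Then $\Ind(X,U)=0$, provided that one of the following holds.
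\begin{enumerate}
\item The Poincar\'e map of each periodic orbit of $Y$ in $U$ along which $X$ and $Y$ are collinear has an eigenvalue of modulus different from one.
\item The flow of $Y$ preserves a $C^3$ plane field transverse to $Y$.
\end{enumerate}
\end{thm}

The general $C^3$ case is left open in~\cite{ABS}. Theorem~\ref{thm:main} removes both hypotheses and lowers the regularity. The principal difficulty comes from periodic orbits whose Poincar\'e map may be tangent to the identity, and near which the collinearity locus may be a complicated closed set.

\subsection{A maximum principle for displacements}

One step of our proof resembles an argument in the work of Bonatti--Kim--Koberda--Triestino~\cite{BKKT} on small $C^1$ actions of semidirect products $H\rtimes\bZ$, which builds on ideas of Thurston~\cite{Thurston}, Bonatti~\cite{Bonatti89} and McCarthy~\cite{McCarthy}. There, one follows the displacement vectors of the generators of $H$ along an orbit of the generator of $\bZ$. These vectors evolve almost linearly, with an error that is small compared to the largest displacement. If the monodromy is hyperbolic, then starting from a point of maximal displacement gives a contradiction, unless all the displacements vanish.

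In our situation, the generator of $\bZ$ is a return map $P$ of $Y$, and the role of $H$ is played by the vector field $N$ that $X$ induces on a cross section. We measure $N$ in units of the displacement $w$ of $P$. Since $P$ commutes with $N$, the monodromy is trivial, and we need a substitute for hyperbolicity. We will see that every configuration which could contribute to the index forces the components of $N$ to vanish in each fundamental domain of $P$. In class $C^2$ this gives $|N|\le Cw^2$, so that $|N|/w$ tends to zero at a fixed point of $P$. We then start from a point where $|N|/w$ is maximal, and show that $N$ vanishes. Orbits of $P$ may be sheared by an uncontrolled amount, so we transport an area form and the flux of $N$, rather than individual vectors. The outcome is Lemma~\ref{l:kopell}, a planar analogue of a lemma of Kopell~\cite{Kopell}.

Two ingredients are taken from earlier work. The use of Sard's theorem, semicontinuity and the Denjoy--Schwartz theorem to place the zeros of $X$ on a surface follows~\cite{ABS}. The observation that a nonzero winding number forces $N$ to turn along the segment from a point to its image under $P$ is due to Bonatti--Santiago~\cite{BS}.

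\subsection{The role of regularity}

Lima's theorem holds for continuous actions. In contrast, some regularity is necessary in Theorem~\ref{thm:main}.

\begin{prop}\label{p:c0}
On an open solid torus there are continuous, uniquely integrable vector fields $X$ and $Y$ with commuting local flows, such that $Y$ is nowhere zero and the zero set of $X$ is a circle of index $\pm1$.
\end{prop}

The example is explicit, and is given in Section~\ref{sec:low}.

\section{Preliminaries}

We collect here the facts that will be used in the proof. We write $A\lesssim B$ or $A=O(B)$ when $|A|\le CB$ for a constant $C$, and $A\asymp B$ when $A\lesssim B\lesssim A$.

\subsection{The index as a winding number}

The index $\Ind(X,U)$ depends only on the germ of $X$ along its zero set $K$ in $U$. It is unchanged by small perturbations of $X$, and it is multiplied by $d$ upon passing to a $d$--fold cover of a neighborhood of $K$.

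\begin{lem}\label{l:index}
Suppose that $X=aE_1+bE_2+gE_3$ near $K$, where $(E_1,E_2,E_3)$ is a continuous frame and $g$ is a $C^1$ function without critical points. Let $S\sse\{g=0\}$ be a compact surface containing $K$ in its interior, oriented by means of the frame and $dg$. Then up to sign, $\Ind(X,U)$ is the total winding number of $(a,b)$ along $\partial S$.
\end{lem}

\begin{proof}
The set $K$ has a neighborhood $S\times[-\epsilon,\epsilon]$ in which $g$ is the second coordinate. The index is the degree of $(a,b,g)$ on this neighborhood. For small $\epsilon$, this map is homotopic to $(a,b)|_S\times\mathrm{id}$ through maps without zeros on the boundary.
\end{proof}

\subsection{The normal component}\label{ss:normal}

The following facts are standard; cf.~\cite{ABS,BS}. Let $X$ and $Y$ be commuting $C^2$ vector fields, and let $\phi_s$ be the local flow of $Y$. On an open set carrying a smooth $1$--form $\alpha$ with $\alpha(Y)>0$, we write
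\[X=N+fY,\qquad f=\alpha(X)/\alpha(Y).\]
We regard $N$ as a section of the normal bundle $\nu=TM/\bR Y$. This bundle is identified with $\ker\alpha$, and along a disk $D$ transverse to $Y$ it is also identified with $TD$.

Let $L_s$ be the linear flow induced by $\phi_s$ on $\nu$. Since $X$ is invariant, we have $N\circ\phi_s=L_sN$. In particular, a holonomy map $P$ between smooth transverse disks is a $C^2$ map satisfying $P_*N=N$. Applying $\alpha$ to the identity $[Y,X]=0$ gives $\alpha(Y)\cdot Yf=(\mathcal{L}_Y\alpha)(N)$. Hence, on compact sets and for bounded $s$, we have
\begin{equation}\label{eq:drift}
|N\circ\phi_s|\asymp|N|,\qquad |f\circ\phi_s-f|\lesssim|N|.
\end{equation}

At a zero $z$ of $N$, the derivative $DN(z)$ is an endomorphism of $\nu_z$, and $df(z)$ is a linear form on $\nu_z$. The flow $L_s$ conjugates $DN(z)$ to $DN(\phi_sz)$. If $DN(z)=0$, then~\eqref{eq:drift} shows that $L_s$ preserves $df$ along the orbit of $z$. Finally, if $c=f(z)$ then the derivative of $X-cY$ at $z$ is $v\mapsto DN(v)+df(v)Y$. Therefore,
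\begin{equation}\label{eq:image}
Y(z)\in\im D(X-cY)(z)\quad\Longleftrightarrow\quad df(z)\text{ is nonzero on }\ker DN(z).
\end{equation}

\subsection{Critical values and minimal sets}

We will use two classical theorems.

\begin{thm}[Morse~\cite{Morse}]\label{t:morse}
The critical values of a real valued $C^2$ function on a manifold of dimension at most two form a set of measure zero.
\end{thm}

\begin{thm}[Schwartz~\cite{Schwartz}]\label{t:schwartz}
A minimal set of a $C^2$ flow on a closed connected surface is a fixed point, a periodic orbit, or the whole surface.
\end{thm}

\subsection{Interpolation}

Let $u$ be a $C^2$ function on an interval, vanishing at distinct points $y'$ and $y''$. Then
\begin{equation}\label{eq:two}
|u(y)|\le\|u''\|_\infty\,|y-y'|\,|y-y''|.
\end{equation}
If $u$ is a $C^2$ function on a closed disk with center $z$ and radius $r$, then Taylor's formula gives
\begin{equation}\label{eq:landau}
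|Du(z)|\le\|u\|_\infty/r+r\|D^2u\|_\infty.
\end{equation}

\section{Proof of Theorem~\ref{thm:main}}

Suppose for a contradiction that $\fa$ has no common zero in $U$. Then it has none in $\overline U$, and by compactness the same is true of a finite subfamily containing $X$. We may thus assume that $\fa$ is a finite dimensional vector space. We write $\fa(z)=\{Y(z): Y\in\fa\}$. The zero set of each member of $\fa$ is invariant under the local flows of all the others.

\subsection{Reducing to a generic vector field}\label{ss:reduce}

\begin{lem}\label{l:generic}
There is a residual set of $X\in\fa$ such that the following hold at every zero $z$ of $X$.
\begin{enumerate}
\item\label{g1} $\dim\fa(z)\le1$;
\item\label{g2} $\fa(z)\sse\im DX(z)$;
\item\label{g3} given a neighborhood of $z$, every member of $\fa$ close enough to $X$ has a zero in that neighborhood.
\end{enumerate}
\end{lem}

\begin{proof}
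Choose countably many compact balls whose interiors form a basis of the topology of $M$. For each ball, the members of $\fa$ having a zero in it form a closed set. The boundaries of these closed sets are nowhere dense, and~\eqref{g3} holds outside of their union.

Fix a basis of $\fa$. In a chart, the failure of~\eqref{g1} or~\eqref{g2} at a zero $z$ of $X$ is a semialgebraic condition on $X$ and on the $1$--jets of the basis vectors at $z$. The exceptional vector fields therefore form a $\sigma$--compact subset of $\fa$, and it suffices to show that this subset has measure zero. We do this using Fubini's theorem.

For~\eqref{g1}, fix $X\in\fa$ and basis vectors $Y_1,Y_2$. On the open set where $Y_1$ and $Y_2$ are independent, they span a foliation, and there are countably many transverse arcs which together meet every leaf. If $X-c_1Y_1-c_2Y_2$ has a zero in this open set, then it has one on one of the arcs. The pair $(c_1,c_2)$ then lies in the image of this arc under a $C^1$ map, namely the one recording the orthogonal projection of $X$ to the span of $Y_1$ and $Y_2$. Such pairs form a set of measure zero.

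For~\eqref{g2}, fix $X\in\fa$ and a basis vector $Y$. Suppose that $X-cY$ vanishes at $z$, and that $Y(z)$ is not in the image of its derivative. This condition is invariant under the flow of $Y$, so we may assume that $z$ lies on one of countably many small disks $D$ transverse to $Y$. Write $X=N+fY$ near $D$. By~\eqref{eq:image}, we have $f(z)=c$ and $df(z)=0$ on $\ker DN(z)$. If $DN(z)$ is invertible, then $z$ is one of the countably many isolated zeros of $N|_D$. If $DN(z)=0$, then $z$ is a critical point of $f|_D$. If $DN(z)$ has rank one, then $z$ lies in the regular part of the zero set of one of the two components of $N|_D$. This is a $C^2$ curve tangent to $\ker DN(z)$, and so $z$ is a critical point of the restriction of $f$ to the curve. By Theorem~\ref{t:morse}, the possible values of $c$ form a set of measure zero.
\end{proof}

A small perturbation within $\fa$ does not change the index, so we now assume that $X$ satisfies Lemma~\ref{l:generic}. Let $K$ be the zero set of $X$ in $U$. It is compact and invariant, and $\fa(z)$ is a line for each $z\in K$. After passing to a finite cover of a neighborhood of $K$, we may assume that $M$ and this line field are oriented.

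Using a partition of unity, we find a $C^2$ vector field $V$ near $K$ such that $V(z)$ spans $\fa(z)$ for all $z\in K$. Choose a smooth $1$--form $\alpha$ with $\alpha(V)>0$ near $K$, and set $g=\alpha(X)$. Along $K$ we have $dg=\alpha\circ DX$. This form is nonzero by Lemma~\ref{l:generic}~\eqref{g2}, and it vanishes on $V$. After shrinking our neighborhood of $K$, we conclude that $\alpha$ and $dg$ are everywhere independent, and that
\[F=\{g=0\}\]
is an oriented $C^2$ surface containing $K$. Fix a $C^1$ frame $(n,e)$ of $\ker\alpha$ such that $dg(n)>0$ and $dg(e)=0$. Along $F$, the vector field $X$ is a section of $\ker\alpha$.

The \emph{winding number} of a closed curve in $F\setminus K$ will mean the winding number of $X$ in the frame $(n,e)$. Let $S\sse F$ be a compact surface containing $K$ in its interior. By Lemma~\ref{l:index}, we will have a contradiction once we show that the total winding number of $\partial S$ is zero.

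The flow of $V$ on $K$ extends to a flow on $F$, as follows. Let $F'$ be a smooth surface that is $C^1$--close to $F$ near $S$, and let $\pi$ be the projection to $F'$ along a smooth vector field transverse to $F$. Near $S$, the restriction $\pi|_F$ is a $C^2$ diffeomorphism. Thus $D\pi(V)\circ(\pi|_F)^{-1}$ is a $C^2$ vector field on $F'$, and $\pi$ sends the orbits of $V$ in $K$ to its orbits. We cut this vector field off away from $\pi(K)$, and transport its flow back to $F$. Since a neighborhood of its support embeds in a closed surface, Theorem~\ref{t:schwartz} applies: \emph{every minimal set in $K$ that is nowhere dense in $F$ is a periodic orbit}.

\subsection{A planar version of Kopell's Lemma}

This subsection is independent of the previous one. Let $P$ be a $C^2$ local diffeomorphism and $N$ a $C^2$ vector field, defined on an open subset of the $(x,y)$--plane. Let $t$ be a $C^2$ function with $\partial t/\partial x\ne0$. We use $(t,y)$ as coordinates, and write
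\begin{equation}\label{eq:P}
P(t,y)=\bigl(t+\delta(t,y),\,y-w(t,y)\bigr),\qquad h_t(y)=y-w(t,y).
\end{equation}
The functions $\delta$, $w$, $Nx$ and $Ny$ are $C^2$ in these coordinates, while $Nt$ is $C^1$. We assume that
\begin{equation}\label{eq:standing}
P_*N=N,\qquad|\delta|\lesssim|N|,\qquad h_t'(y)>0.
\end{equation}

\begin{lem}\label{l:kopell}
Suppose that $w(0,0)=0$. Suppose also that there is $\theta>0$ such that the following hold for all $(t,y)$ near the origin with $y>0$ and $|t|\le\theta y$:
\begin{enumerate}[\normalfont(a)]
\item $w(t,y)>0$;
\item each of the functions $Nx$ and $Ny$ has a zero on the segment $\{t\}\times[y,h_t^{-1}(y)]$.
\end{enumerate}
Then $N(0,y)=0$ for all sufficiently small $y>0$.
\end{lem}

\begin{proof}
We put $h=h_0$, $a=Nt$ and $b=Ny$. Derivatives, areas and divergences are taken in the coordinates $(t,y)$.

\smallskip
\emph{Step 1: Estimates near the axis.}
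We have $h_t'\asymp1$ near the origin. If $h_t(y)\le y'\le y$, then
\[w(t,y')=(y'-h_t(y))+(h_t(y)-h_t(y'))\asymp w(t,y).\]
So $w$ changes by a bounded factor over a bounded number of fundamental domains of $h_t$. For $(t,y)$ in the cone of the hypothesis, we apply~(b) at $y$ and at $h_t^{-2}(y)$. This gives two distinct zeros of each of $Nx$ and $Ny$, within distance $O(w)$ of $(t,y)$. By~\eqref{eq:two} and~\eqref{eq:standing}, we have $|N|+|\delta|\lesssim w^2$ in the cone.

Since $w$ is Lipschitz, we have $w(0,y)\lesssim y$. Hence for small $\epsilon>0$ and $0<y\le\epsilon$, the disk of radius $2\epsilon w(0,y)$ about $(0,y)$ lies in the cone, and $w\asymp w(0,y)$ on it. We apply~\eqref{eq:landau} to $Nx$, $Ny$ and $\delta$. It follows that on the region
\[\TT=\{0<y\le\epsilon,\ |t|\le\epsilon w(0,y)\}\]
we have
\begin{equation}\label{eq:apriori}
w\asymp w(0,y),\qquad|N|+|\delta|\lesssim w^2,\qquad|DN|+|D\delta|\lesssim w.
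\end{equation}
For $z\in\TT$, these bounds and Taylor's formula give
\[\det DP(z)=1-w_y(z)+O(w(z)),\qquad w(Pz)=w(z)\bigl(1-w_y(z)+O(w(z))\bigr).\]
Here $1-w_y\asymp1$. The sum of $w$ along a segment of orbit in $\TT$ is the total decrease of $y$, which is $O(\epsilon)$. Taking products, we obtain
\begin{equation}\label{eq:jac}
\det DP^j(z)\asymp\frac{w(P^jz)}{w(z)}\qquad\text{whenever }z,Pz,\ldots,P^jz\in\TT.
\end{equation}

\smallskip
\emph{Step 2: A point of maximal displacement.}
Suppose that the conclusion fails. By~\eqref{eq:apriori}, the ratio $|N|/w$ tends to zero along the axis $t=0$ as $y\to0$. We can therefore find arbitrarily small $y_0>0$ such that
\[\EE:=\frac{|N(0,y_0)|}{w(0,y_0)}=\max_{0<y\le y_0}\frac{|N(0,y)|}{w(0,y)}>0.\]
Put $w_0=w(0,y_0)$ and
\[\rho=\Lambda\EE y_0.\]
We will choose a large constant $A$, then a large constant $\Lambda$, and finally a small $y_0$. No implied constant will depend on $y_0$. Since $\EE\lesssim w_0$, we may assume that $\rho\le\EE$ and that $\rho/w_0$ is as small as we like.

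Let $y_1$ be the largest number in $(0,y_0)$ with $w(0,y_1)=A\rho$. As $\rho/w_0$ is small, we have $y_1<h^3(y_0)$. Consider the strip
\[\Sigma=[-4\rho,4\rho]\times[h^3(y_1),y_0].\]
On its axis we have $w\gtrsim A\rho$, with an implied constant independent of $A$. We fix $A$ so large that $\Sigma\sse\TT$, and that $h_t(y_1)\ge h^2(y_1)$ for $|t|\le4\rho$.

By the maximality of $\EE$ and by~\eqref{eq:apriori}, on $\Sigma$ we have
\[|\delta|\lesssim|N|\lesssim(\EE+\rho)w\lesssim\EE w,\]
with implied constants independent of $\Lambda$. So, as long as an orbit stays in $\Sigma$, its $t$--coordinate changes by $O(\EE y_0)$ in total. We fix $\Lambda$ so that this change is at most $\rho/2$. From now on, implied constants may depend on $A$ and $\Lambda$.

It follows that an orbit starting in the rectangle
\[R=[-3\rho,3\rho]\times[h(y_0),y_0]\]
descends through $\Sigma$ and leaves it through the bottom side. Along the way it visits the range $h^2(y_1)\le y\le y_1$, by the choice of $A$ and the monotonicity of $h_t$.

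\smallskip
\emph{Step 3: Transporting an area form.}
Choose a smooth function $0\le\Psi\le1$ that equals $1$ on $[-\rho,\rho]\times[h^2(y_1),y_1]$, is supported in $(-2\rho,2\rho)\times(h^3(y_1),h^{-1}(y_1))$, and satisfies $|D\Psi|\lesssim1/\rho$. On its support we have $w\asymp\rho$. Thus an orbit descending through $\Sigma$ meets the support a bounded number of times, and~\eqref{eq:apriori} gives
\[|\dv(\Psi N)|\lesssim\rho.\]
For $z\in R$, define
\[m(z)=\sum_j\Psi(P^jz)\det DP^j(z),\]
where $j\ge0$ runs over the times before the orbit of $z$ leaves $\Sigma$. Since $\Psi$ vanishes near $\partial\Sigma$, the function $m$ is $C^1$. From Step 2 and~\eqref{eq:jac}, we have
\begin{equation}\label{eq:m}
0\le m\lesssim\rho/w_0\ \text{ on }R,\qquad m\asymp\rho/w_0\ \text{ for }|t|\le\rho/2,\qquad m=0\ \text{ for }|t|\ge5\rho/2.
\end{equation}
Let $\omega=\Psi\,\iota_N(dt\wedge dy)$. Since $P_*N=N$, we have $m\,\iota_N(dt\wedge dy)=\sum_j(P^j)^*\omega$. Taking exterior derivatives yields
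\begin{equation}\label{eq:div}
|\dv(mN)(z)|=\Bigl|\sum_j\dv(\Psi N)(P^jz)\det DP^j(z)\Bigr|\lesssim\rho^2/w_0\qquad\text{for }z\in R.
\end{equation}

\smallskip
\emph{Step 4: Estimating the flux.}
For $h(y_0)\le y\le y_0$, put $\Phi(y)=\int_{-3\rho}^{3\rho}mb\,dt$. By~\eqref{eq:m} and~\eqref{eq:div}, we have
\[|\Phi'(y)|=\Bigl|\int_{-3\rho}^{3\rho}\dv(mN)\,dt\Bigr|\lesssim\rho^3/w_0.\]
The rectangle $R$ has height $w_0$, so $\Phi$ varies by $O(\rho^3)$. On the other hand, \eqref{eq:apriori} gives $b(t,y)=b(0,y)+O(\rho w_0)$ on $R$, and so
\[\Phi(y)=b(0,y)\int_{-3\rho}^{3\rho}m\,dt+O(\rho^3),\qquad\text{where}\quad\int_{-3\rho}^{3\rho}m\,dt\asymp\rho^2/w_0.\]
By hypothesis~(b), the function $b(0,\cdot)$ vanishes somewhere on $[h(y_0),y_0]$. Hence $\Phi=O(\rho^3)$ on this whole interval, and we conclude that
\begin{equation}\label{eq:b}
|b|\lesssim\rho w_0\qquad\text{on }R.
\end{equation}

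To estimate $a$, let $0\le\kappa(y)\le1$ be a smooth function supported in $(y_0-\rho,y_0)$, with $\int\kappa\asymp\rho$ and $|\kappa'|\lesssim1/\rho$. Integrating $\dv(t\kappa mN)$ over $R$, and using~\eqref{eq:m}, \eqref{eq:div} and~\eqref{eq:b}, we get
\[\int_Rm\kappa a=-\int_Rmt\kappa'b-\int_Rt\kappa\dv(mN)=O(\rho^4)+O(\rho^5/w_0)=O(\rho^4).\]
We have $\int_Rm\kappa\asymp\rho^3/w_0$, and $a=a(0,y_0)+O(\rho w_0)$ on the part of $R$ where $\kappa\ne0$. Therefore $|a(0,y_0)|\lesssim\rho w_0$. Together with~\eqref{eq:b}, this gives
\[\EE=\frac{|N(0,y_0)|}{w_0}\lesssim\rho=\Lambda\EE y_0.\]
For small $y_0$, this contradicts $\EE>0$.
\end{proof}

The cone required in Lemma~\ref{l:kopell} need not exist at a given zero of $w$. We can always find one nearby, by touching the zero set of $w$ from above with a parabola.

\begin{lem}\label{l:cone}
Let $w$ be continuous near $\{0\}\times[0,y_+]$, with $w(0,0)=0$ and $w(0,y)>0$ for $0<y\le y_+$. Let $0<y_-<y_+$ and $\eta>0$. Then there exist $\theta>0$ and a zero $(t_*,y_*)$ of $w$, with $0\le y_*<y_-$, such that the cone
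\[\CC=\{y_*<y\le y_+,\ |t-t_*|\le\theta(y-y_*)\}\]
is contained in $\{|t|<\eta\}$ and $w>0$ on $\CC$.
\end{lem}

\begin{proof}
Decrease $\eta$ so that $w>0$ on $[-\eta,\eta]\times[y_-,y_+]$, and pick $\lambda>y_+/\eta^2$. Let $(t_*,y_*)$ maximize $y-\lambda t^2$ among the zeros of $w$ in $[-\eta,\eta]\times[0,y_+]$. The maximum is nonnegative, so $|t_*|<\eta$. We also have $y_*<y_-$. For small $\theta$, the cone $\CC$ lies in $\{|t|<\eta\}$ and strictly above the parabola $y-\lambda t^2=y_*-\lambda t_*^2$. So $w$ does not vanish on $\CC$, and it is positive there since $\CC$ is connected.
\end{proof}

\subsection{Periodic orbits}

We return to the setting of Subsection~\ref{ss:reduce}. A periodic orbit $\gamma\sse K$ has two sides in the oriented surface $F$. By a \emph{collar} we mean an open annulus in $F$ that is adjacent to $\gamma$ on one side.

\begin{prop}\label{p:sides}
On each side of a periodic orbit $\gamma\sse K$, one of the following holds.
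\begin{enumerate}
\item\label{s1} Some collar is contained in $K$.
\item\label{s2} There are arbitrarily thin collars bounded by $\gamma$ and by another periodic orbit in $K$.
\item\label{s3} Some collar is disjoint from $K$, and its core has winding number zero.
\end{enumerate}
\end{prop}

\begin{proof}
Choose $Y\in\fa$ with $\alpha(Y)>0$ at one point of $\gamma$, and hence along all of $\gamma$. Near $\gamma$, write $X=N+fY$ as in Subsection~\ref{ss:normal}. Then $F=\{f=0\}$, and $N=X$ on $F$. Along $\gamma$, the kernel of $df$ in $\nu$ is $\bR e$. By Lemma~\ref{l:generic}~\eqref{g2} and~\eqref{eq:image}, either $DN=0$ along $\gamma$, or else $DN$ has rank one and its kernel is nowhere equal to $\bR e$.

Suppose first that $DN$ has rank one. Then $DN(e)\neq0$ along $\gamma$, so a thin collar is disjoint from $K$, and its core has the same winding number as $DN(e)$. The line fields $\ker DN$ and $\im DN$ are both invariant under $L_s$. Hence they either coincide or are everywhere transverse, and they have the same winding number in the frame $(n,e)$. This number is zero, since $\ker DN$ avoids $\bR e$. So~\eqref{s3} holds.

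We assume from now on that $DN=0$ along $\gamma$. Take a smooth disk $D$ transverse to $Y$ at a point $p\in\gamma$. Choose smooth coordinates $(x,y)$ on $D$ centered at $p$, such that $\partial f/\partial x\ne0$ and such that the given side of $\gamma$ corresponds to $y>0$. Put $t=f|_D$. Let $P$ be the second return map to $D$ of either $Y$ or $-Y$, and write it as in~\eqref{eq:P}.

By~\eqref{eq:drift} we have $|\delta|\lesssim|N|$, and hence $D\delta(p)=0$. So $h_0'(0)=\det DP(p)>0$, and~\eqref{eq:standing} holds near $p$. Note that $P(t,y)=(t,h_t(y))$ at each zero of $N$. Thus, the zeros of $N$ on each level of $t$ are invariant under $h_t$ and $h_t^{-1}$. This has the following consequence.
\begin{itemize}
\item[($*$)] Suppose that $w>0$ on a segment $\{t\}\times J$ containing a zero of $N$. Then $N$ has a zero in every fundamental domain $\{t\}\times[h_t(y),y]$ that is contained in this segment.
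\end{itemize}

If zeros of $N$ that are fixed by $P$ accumulate on $p$ along the half axis $\{t=0,\ y>0\}$, then~\eqref{s2} holds. Two cases remain.

\smallskip
\emph{Case 1: zeros of $N$ accumulate on $p$ along the half axis, but those near $p$ are not fixed by $P$.}
Take such a zero $(0,y_+)$ near $p$, and choose between $Y$ and $-Y$ so that $h_0(y_+)<y_+$. The iterates $h_0^j(y_+)$ decrease to a fixed zero of $N$, which must be $p$. It follows that $w(0,y)>0$ for $0<y\le y_+$.

We claim that $N(0,y)=0$ for all $0<y<y_+$, which implies~\eqref{s1}. Suppose instead that $N(0,y')\neq0$. Choose $0<y_-<\min(y',h_0(y_+))$. We apply Lemma~\ref{l:generic}~\eqref{g3} to the vector fields $X-tY$ at the zero $(0,h_0(y_+))$, and slide the resulting zeros along $Y$ onto $D$. This gives $\eta>0$ such that $N$ has a zero on $\{t\}\times(y_-,y_+)$ whenever $|t|<\eta$. We may also assume that $N(t,y')\ne0$ for these $t$.

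Let $(t_*,y_*)$ and $\CC$ be furnished by Lemma~\ref{l:cone}. For $t$ near $t_*$, the cone $\CC$ contains $\{t\}\times[y_-,y_+]$. So by~($*$), the hypotheses of Lemma~\ref{l:kopell} hold with $(t_*,y_*)$ as the origin. Hence $N(t_*,y)=0$ for all $y>y_*$ close to $y_*$. The iterates $h_{t_*}^j(y')$ decrease to $y_*$, so they are eventually zeros of $N$. Applying $h_{t_*}^{-1}$ repeatedly, we find that $N(t_*,y')=0$. This is a contradiction.

\smallskip
\emph{Case 2: $N$ has no zero on the half axis near $p$.}
Then a thin collar is disjoint from $K$. Let $\ell$ be the winding number of its core. We suppose that $\ell\neq0$ and derive a contradiction, which will prove~\eqref{s3}.

Fix a smooth vector field near $\gamma$ that is transverse to the levels of $f$ and agrees with $\partial/\partial x$ along $D$. Let $z=(t,y)\in D$ be near $p$, with $N(z)\neq0$. We project the orbit segment from $z$ to $Pz$ onto the level $\{f=t\}$ along this vector field. The result is a path $\beta_z$ from $(t,y)$ to $(t,h_t(y))$.

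By~\eqref{eq:drift}, the path $\beta_z$ stays within $O(|N(z)|)$ of the orbit segment. Since $DN=0$ on $\gamma$, the value of $N$ at the point of $\beta_z$ with time parameter $s$ is
\[L_s(p)N(z)+o(|N(z)|)\qquad\text{as }z\to p,\]
where all vectors are written in the frame $(n,e)$. Now $L_s(p)$ preserves $df$, so it preserves the line $\bR e$ and each of the two half planes that this line bounds. We conclude that $N$ does not vanish on $\beta_z$, and that its angle changes by at most $\pi+o(1)$ between the endpoints of $\beta_z$.

Let $\sigma_z$ be the segment from $(t,h_t(y))$ to $(t,y)$. Let $\Omega$ be the open set of points $z$ near $p$ such that $N$ has no zero on $\sigma_z$. For $z\in\Omega$, the winding number of $N$ along the loop formed by $\beta_z$ and $\sigma_z$ is defined, and it is locally constant in $z$. When $z=(0,y)$ with $y>0$ small, this loop runs twice around the collar, and so the winding number is $\pm2\ell$.

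Let $\Omega_0$ be the component of $\Omega$ containing these points. For $z\in\Omega_0$, the angle of $N$ changes by at least $3\pi-o(1)$ along $\sigma_z$. The frame is almost constant near $p$, so we obtain the following.
\begin{itemize}
\item[($**$)] If $z\in\Omega_0$, then $w(z)\neq0$, and each of $Nx$ and $Ny$ has a zero on $\sigma_z$.
\end{itemize}
In particular, $w$ has a constant sign on the half axis near $p$, and $|N|=o(|w|)$ there.

This discussion applies to both $P$ and $P^{-1}$, and we claim that the sign is positive for one of them. Indeed, suppose that it is negative for both. Let $\bar h_t$ be the analogue of $h_t$ for $P^{-1}$. For $z=(0,y)$ with $y>0$ small, we would have
\[y=\bar h_{\delta(z)}(h_0(y))\ge\bar h_0(h_0(y))-O(|N(z)|)>h_0(y)-o(|w(z)|)>y,\]
which is absurd. We may therefore assume that $w(0,y)>0$ for $0<y\le y_+$, where $y_+$ is small.

Choose $0<y_-<h_0(y_+)$. Then choose $\eta>0$ such that $(t,y_+)\in\Omega_0$ and $h_t(y_+)>y_-$ for $|t|<\eta$. Let $(t_*,y_*)$ and $\CC$ be furnished by Lemma~\ref{l:cone}. For $t$ near $t_*$, the cone contains the fundamental domain $\sigma_{(t,y_+)}$, which is free of zeros of $N$. By~($*$), there is no zero of $N$ in $\CC$ on these levels.

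Moving down such a level from $(t,y_+)$, we see that $z\in\Omega_0$ as long as $\sigma_z\sse\CC$. By~($**$), the hypotheses of Lemma~\ref{l:kopell} hold with $(t_*,y_*)$ as the origin. That lemma produces zeros of $N$ in $\CC$ on the level $t_*$, which is the desired contradiction.
\end{proof}

\subsection{Finishing the proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We keep the notation of Subsection~\ref{ss:reduce}, and show that the total winding number of $\partial S$ is zero. Let $\OO$ be the union of the components of $S\setminus K$ that meet $\partial S$, and let
\[\Gamma=\overline\OO\setminus\OO\sse K.\]
The set $\Gamma$ is compact and nowhere dense in $F$. It is also invariant, because the flow on $F$ preserves both $K$ and its complement.

Let $\gamma\sse\Gamma$ be a periodic orbit. On a side of $\gamma$ of type~\eqref{s1} or~\eqref{s2} in Proposition~\ref{p:sides}, a suitable collar is disjoint from $\OO$, and hence from $\Gamma$. On a side of type~\eqref{s3}, a thin collar is disjoint from $K$, and so again from $\Gamma$. Thus $\gamma$ is open in $\Gamma$.

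The nonperiodic points of $\Gamma$ therefore form a compact invariant set. If this set were nonempty, then it would contain a minimal set that is nowhere dense in $F$ and is not a periodic orbit. We saw that there is no such minimal set. Hence $\Gamma$ is a union of periodic orbits, and by compactness there are finitely many of them.

The set $\OO$ approaches these orbits only along collars of type~\eqref{s3}. Removing thin such collars from $\OO$, we obtain a compact oriented surface on which $X$ does not vanish. Its boundary consists of $\partial S$ and of finitely many curves with winding number zero. So the total winding number of $\partial S$ is zero. By Lemma~\ref{l:index} we have $\Ind(X,U)=0$, contrary to the hypothesis.
\end{proof}

\section{Lower regularity and questions}\label{sec:low}

We close by discussing what happens below regularity $C^2$.

\subsection{Continuous vector fields}

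In the following example, the normal component of $X$ winds around the core circle on one side of an invariant annulus, and does not wind on the other side.

\begin{proof}[Proof of Proposition~\ref{p:c0}]
We work on $\bR\times(-1,1)\times\bR/\bZ$, with coordinates $(t,y,s)$. We will define $Y$ and $N$, and put $X=N+tY$. For $y\le0$, we set $Y=\partial_s$ and $N=y\,\partial_y$. Then $X$ and $Y$ commute there.

For $y>0$, let $\varphi=2\pi(t/y-s)$, which is well--defined modulo $2\pi$. In the local coordinates $(y,\varphi,s)$, we set
\[T=1+y^{1/2}\sin\varphi,\qquad Y=T^{-1}\partial_s,\qquad N=-2y^{3/2}\sin\varphi\,\partial_y-y^{1/2}\cos\varphi\,\partial_\varphi.\]
We have $NT=-y$ and $Yt=y/T$. Since $N$ commutes with $\partial_s$, it follows that
\[[Y,X]=\Bigl(\frac{NT}{T}+Yt\Bigr)Y=0.\]
In the original coordinates $(t,y,s)$, these vector fields read
\[Y=T^{-1}(\partial_s+y\,\partial_t),\qquad
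N=-\Bigl(2ty^{1/2}\sin\varphi+\frac{y^{3/2}}{2\pi}\cos\varphi\Bigr)\partial_t-2y^{3/2}\sin\varphi\,\partial_y.\]
So $X$ and $Y$ are continuous across $y=0$, and $Y$ never vanishes.

Near $y=0$, the $y$--components of $X$ and $Y$ are $O(|y|)$. Thus no trajectory enters or leaves the annulus $\{y=0\}$. On each of the sets $\{y>0\}$ and $\{y\le0\}$, the two vector fields are smooth and commute. Hence they are uniquely integrable, and their local flows commute.

The zero set of $X$ is the circle $\{t=y=0\}$. We apply Lemma~\ref{l:index} with the frame $(\partial_t,\partial_y,Y)$ and the surface $S=\{t=0,\ |y|\le1/2\}$. The vector field $N$ makes one full turn along $y=1/2$, and it is constant along $y=-1/2$. So the index is $\pm1$.
\end{proof}

\subsection{Questions}

The $C^2$ hypothesis enters the proof of Theorem~\ref{thm:main} through Theorem~\ref{t:morse}, Theorem~\ref{t:schwartz} and Lemma~\ref{l:kopell}. The first two fail in class $C^1$, by examples of Whitney~\cite{Whitney} and Denjoy~\cite{Denjoy}. The classical lemma of Kopell fails there as well~\cite{Pixton}. The remaining part of Conjecture~\ref{conj:main} therefore seems to require a different argument.

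\begin{que}
Does Theorem~\ref{thm:main} hold for vector fields of class $C^{1+\tau}$, for some $\tau<1$? Does it hold in class $C^1$?
\end{que}

Bonatti~\cite{Bonatti89} proved a version of Lima's theorem for commuting diffeomorphisms of the sphere that are $C^1$--close to the identity. It is natural to ask for a similar version of our result.

\begin{que}
Let $X$ and $U$ be as in Theorem~\ref{thm:main}, with $M$ closed. Is there a neighborhood of the identity in $\mathrm{Diff}^2(M)$ such that every diffeomorphism in it that preserves $X$ fixes a zero of $X$ in $U$?
\end{que}

\end{document}
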